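\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ur}{\underline{\varrho}}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\JB}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ob}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ev}{\operatorname{ev}}
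\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Subcritical instability for the Stokes-transport equation]{Subcritical instability of the two-dimensional Couette flow for the Stokes-transport equation in a finite channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Stokes-transport system in a periodic channel with a sliding wall, near the steady states formed by the Couette flow and a stratified density $R\ur(y)$. If heavy fluid lies above light fluid somewhere, the shear keeps this state linearly stable until $R$ reaches a critical value $R_c$. We prove that, for every smooth profile of this kind which is constant near the walls, nonlinear instability begins strictly before $R_c$. Given $s<\frac32$, for all $R<R_c$ close enough to $R_c$ the linearized evolution is bounded and damped, and yet a nontrivial solution leaves the steady state at $t=-\infty$ in $H^s\cap L^\infty$. Consequently, smooth perturbations that are arbitrarily small in these norms produce a velocity of fixed size and change the stratification permanently. The velocity of this solution is of order $t^{-2}$, and no solution can leave faster. The mechanism is a self-similar cascade of cubic echoes in a critical layer of width $1/|t|$.
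\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/2\pi\mathbb Z$. We study the Stokes-transport equation in the channel $\Omega=\T\times[0,1]$,
\begin{equation}\label{ST}
\begin{cases}
\pa_t\varrho+u\cdot\nabla\varrho=0,\\
-\Delta u+\nabla p=-\varrho e_2,\qquad \nabla\cdot u=0,\\
u|_{y=0}=(0,0),\qquad u|_{y=1}=(1,0).
\end{cases}
\end{equation}
It describes a very viscous fluid whose density $\varrho$ is carried by the flow and does not diffuse. The norm $\|\varrho\|_{L^\infty}$ is conserved and controls $u$ in $W^{2,p}$ for $p<\infty$. Thus $u$ is Lipschitz and smooth data give global smooth solutions; see \cite{Leblond,DGL} for the well-posedness theory.

For every profile $\ur(y)$ and every $R>0$, the pair $\varrho=R\ur(y)$, $u=(y,0)$ is a steady state. The parameter $R$ measures gravity against shear. We write $\varrho=R\ur+\rho$, $u=(y,0)+U$ and $\mu=R\ur'$. Then $U=\nabla^\perp\psi=(-\pa_y\psi,\pa_x\psi)$, and
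\begin{equation}\label{pert}
\begin{cases}
\pa_t\rho+y\pa_x\rho+\mu\,\pa_x\psi+U\cdot\nabla\rho=0,\\
\Delta^2\psi=\pa_x\rho,\qquad \psi|_{y=0,1}=\pa_y\psi|_{y=0,1}=0.
\end{cases}
\end{equation}
The shear does not enter the balance of potential energy:
\begin{equation}\label{energy}
\frac{d}{dt}\int_\Omega y\rho=\int_\Omega\rho\,U^2=-\|\nabla U\|_{L^2}^2 ,
\end{equation}
where $U^2$ is the vertical component.

Sinambela, Zhao and Zi \cite{SZZ} proved that these states are asymptotically stable under compactly supported Gevrey-3 perturbations, provided that $\mu$ is compactly supported and small in a Gevrey-3 norm. No sign condition on $\mu$ is needed, so shear can suppress the Rayleigh--Taylor instability. One would like to know how far this suppression extends, and whether the spectrum decides it. A growing or neutral mode $\psi=\phi(y)e^{ik(x-ct)}$ of the linearized equation is a nonzero solution $\phi\in H^2_0(0,1)$ of
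\begin{equation}\label{mode}
(\pa_y^2-k^2)^2\phi=-ik\,\frac{\mu\,\phi}{y-c-i0},\qquad k\in\{1,2,\dots\},\quad \Im c\ge0 .
\end{equation}
The linear threshold is
\[
R_c:=\inf\{R>0:\ \text{\eqref{mode} has a nonzero solution for some }k,c\}.
\]
We show that it always overestimates the range of nonlinear stability.

\subsection{Main Result}

\begin{theorem}\label{main}
Let $\ur\in C^\infty([0,1])$ satisfy
\begin{enumerate}
\item[(a)] (Compact support) $\operatorname{supp}\ur'\subset(0,1)$;
\item[(b)] (Inversion) $\ur'(y)>0$ for some $y$.
\end{enumerate}
Then $0<R_c<\infty$. For each $s\in[0,\frac32)$ there is $R_s<R_c$ such that the following holds for every $R\in(R_s,R_c)$, with constants that may depend on $R$.
\begin{enumerate}
\item (Linear stability and damping) Every solution of the linearization of \eqref{pert} satisfies
\[
\sup_{t\ge0}\|\rho(t)\|_{L^2}^2+\int_0^\infty\|\nabla U(t)\|_{L^2}^2\,dt\le C\|\rho(0)\|_{L^2}^2 .
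\]
\item (Ancient solution) There are $\tau_0\ge1$ and a solution of \eqref{pert} on $(-\infty,-\tau_0]$, vanishing near the walls, such that
\begin{gather*}
\|\rho(t)\|_{H^s}\le C|t|^{s-\frac32},\qquad \|\rho(t)\|_{L^\infty}\le C|t|^{-1},\\
C^{-1}|t|^{-3}\le\int_{-\infty}^t\|U\|_{L^2}^2\,dt'\le\int_{-\infty}^t\|U\|_{H^{9/4}}^2\,dt'\le C|t|^{-3}.
\end{gather*}
It is asymptotically self-similar: for some $y_0\in(0,1)$, $\sigma\in\R$ and $\Psi\in H^2(\Omega)$, the function $\psi^*=t^{-2}\Psi(x-y_0t+\sigma\log|t|,y)$ satisfies
\[
\int_{-\infty}^t\|\psi-\psi^*\|_{H^2}^2\,dt'\le C|t|^{-3-\frac1{20}}.
\]
\item (Nonlinear instability) There is $c_0>0$ with the following property. For every $\epsilon>0$ there are $T>0$ and a mean-zero $\rho_{\rm in}\in C_c^\infty(\T\times(0,1))$ with $\|\rho_{\rm in}\|_{H^s}+\|\rho_{\rm in}\|_{L^\infty}\le\epsilon$, whose solution satisfies
\[
\|U(T)\|_{L^2}\ge c_0,\qquad \int_\Omega y\rho(t)\le-c_0\quad\text{for all }t\ge T .
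\]
\end{enumerate}
\end{theorem}

The rate in part (2) is the fastest possible.

\begin{theorem}\label{liouville}
Assume \textup{(a)}, \textup{(b)} and $0<R<R_c$. Let $\rho$ be a bounded solution of \eqref{pert} on $(-\infty,0]$ such that $\|\rho(t)\|_{L^2}\to0$ and $\int_{-\infty}^t\|U\|^2_{H^{9/4}}dt'=o(|t|^{-3})$ as $t\to-\infty$. Then $\rho\equiv0$.
\end{theorem}

Some comments on these statements are in order.

\begin{remark}
No genericity is assumed: the first neutral mode may be degenerate, and several may appear at once. Condition (b) cannot be dropped. If $\ur'\le0$, then $R\ur$ minimizes the potential energy among its rearrangements, and \eqref{energy} excludes part (2). This structure underlies the stability theory without shear \cite{DGL,Park}.
\end{remark}

\begin{remark}
Theorem \ref{main} concerns $R$ near $R_c$ and perturbations that are small below $H^{3/2}$. It does not conflict with \cite{SZZ}. We do not prove instability for small $R$ or for data that are small in higher norms. In particular, we do not settle the optimality of the Gevrey-3 class conjectured in \cite{SZZ}.
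\end{remark}

\begin{remark}
Nonlinear stability by mixing goes back to \cite{MV,BM}; see \cite{MSZ} for the Boussinesq system without thermal diffusion. The known obstructions to it are of a different nature from Theorem \ref{main}. Lin and Zeng \cite{LZ} found non-shear steady states near the Couette flow of the Euler equation when the vorticity is measured below $H^{3/2}$. Echo chains \cite{Bed,DM,Luo} make high norms grow while the macroscopic field remains small. In neither case does a solution move a fixed distance away in a weak norm. The usual constructions of solutions that do so, such as the unstable manifolds of \cite{LZ2,LWZ}, start from an unstable eigenvalue. Here there is no growing or neutral mode, and the departure is algebraic in time. We are not aware of an earlier proof of nonlinear instability for a linearly stable state of \eqref{ST}.
\end{remark}

\begin{remark}
The cubic integral operator in Section \ref{ideas} comes from the formal theory of unsteady critical layers. It was derived by Hickernell \cite{Hick} for shear flows and by Berk, Breizman and Pekker \cite{BBP} for kinetic instabilities. Explosive solutions with a logarithmically rotating phase are known for the resulting amplitude equations \cite{GL,BBPP}. Those equations contain a time derivative of the amplitude, which is absent from ours. What we add is an exact solution of the full system, issued from a linearly stable state, for every profile. The space-time bounds for the free flow used below are smoothing estimates in the sense of Kato \cite{Kato}.
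\end{remark}

\subsection{Notations}
We write $f=\sum_kf_k(y)e^{ikx}$ and $\hat f_k(\xi)=\int f_ke^{-i\xi y}dy$. The projections on the modes $|k|=1$, $|k|=2$, $|k|\ge2$, $|k|\ge3$ are $\PP_1,\PP_2,\PP_{\ge2},\PP_{\ge3}$. We set $\Delta_k=\pa_y^2-k^2$, and $H^m_k$ is the Sobolev space in $y$ with weight $(k^2+\xi^2)^{m/2}$. The inverses $\Delta^{-2}$ and $\Delta_k^{-2}$ carry the boundary conditions of \eqref{pert}. All stream functions are real, have zero average in $x$ and satisfy these conditions.

We fix $\gamma=\max\{s,\frac54\}$ and a cutoff $\chi\in C_c^\infty(0,1)$ equal to $1$ near $\operatorname{supp}\ur'$. Unless stated otherwise, the constants in $\les$ depend on $\ur,\gamma,\chi$, but not on $R\le R_c$ or on $\tau_0\ge1$. For a function $w$ on $(-\infty,-\tau_0)$ with values in a Hilbert space $E$, let
\[
\|w\|_{Y_\kappa(E)}=\sup_{\tau\ge\tau_0}\tau^{\frac32}(\tau/\tau_0)^\kappa\|w\|_{L^2((-\infty,-\tau);E)},\qquad
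\|\psi\|_{m,\kappa}=\|\psi\|_{Y_\kappa(H^{m+2}(\Omega))}.
\]
Always $-\frac14\le\kappa\le\frac1{20}$. The space $Y_0$ corresponds to decay like $t^{-2}$. An operator is \emph{causal} if its output before any given time depends only on the input before that time. A causal operator that is bounded on $L^2(\R;E)$ acts on $Y_\kappa(E)$ with the same bound.

\subsection{Plan of the paper}
Section \ref{ideas} explains the mechanism. Section \ref{mainest} states five propositions and deduces both theorems from them. Section \ref{linear} treats the linearized operator and Section \ref{transport} the transport equation. Section \ref{layer} constructs the self-similar layer, and Section \ref{nonlinear} estimates the nonlinear interactions around it. Appendix \ref{app} contains the two facts we need about the cubic operator.

\section{Ideas of the proof}\label{ideas}

The discussion in this section is formal. Only its definitions are used later.

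\subsection{Stokes equation}
Let $\cG_k=k^2\Delta_k^{-2}$, so that the vertical velocity is $U^2_k=-\cG_k\rho_k$. Equation \eqref{mode} reads $\phi=T_k(c)\phi$, where
\begin{equation}\label{defT}
T_k(c)\phi=\cG_k\frac{\mu\,\phi}{ik(y-c-i0)} .
\end{equation}
Suppose that a density $n_k(t)\,\delta(y-y_0)e^{ik(x-y_0t)}$ is added to the linearized problem, with $n_k$ slowly varying. The amplitude of the vertical velocity it produces is close to $-n_k(t)\Gamma_k(y)$, where
\begin{equation}\label{defGamma}
\Gamma_k=(1-T_k(y_0))^{-1}\cG_k\delta_{y_0},\qquad \Lambda_k=\Gamma_k(y_0)\qquad(k\ge1).
\end{equation}
Negative $k$ are defined by complex conjugation. Say the first neutral mode has $k=1$. With $\mu_0=\mu(y_0)$, we define $D$ by
\begin{equation}\label{defD}
\pi\mu_0\Lambda_1=D^{-1}-1 .
\end{equation}
Near the threshold, $y_0$ can be chosen so that $D$ is small.

\subsection{Nonlinear interactions and growth mechanism}
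Move with the fluid at height $y_0$, and let $2\Re(a(t)e^{ix})$ be the vertical velocity there. Acting on the background gradient at time $t-2z-z'$, it creates a wave with $k=-1$, which the shear mixes. Two further interactions, at times $t-z-z'$ and $t-z$, move this wave to $k=0$ and then to $k=1$. It unmixes exactly at time $t$. The total echo is $n_1=2\pi\mu_0\cN[a,a,a]$, where
\begin{equation}\label{defN}
\cN[a_3,a_2,a_1](t)=\int_0^\infty\!\!\int_0^\infty z^2\,a_3(t-z)\,a_2(t-z-z')\,\overline{a_1(t-2z-z')}\,dz'dz .
\end{equation}
The echo sustains the wave if $a=-2(D^{-1}-1)\cN[a,a,a]$. This equation is scale invariant. For $a_*=b|t|^{-2+i\sigma}$ with $b>0$ and $t<0$, we have $\cN[a_*,a_*,a_*]=b^2I(\sigma)a_*$, with $I$ computed in Appendix \ref{app}. So we need
\[
-2(D^{-1}-1)\,b^2I(\sigma)=1 .
\]
The argument of $I$ takes every value in $(-\pi,\pi)$. Hence there is a solution with $b\approx|D|^{1/2}\ll1$ as soon as $D$ is small and stays away from the positive direction. We show that such a height $y_0$ always exists, by holomorphy of the dispersion function. The density perturbation then has amplitude $1/|t|$ in a layer of width $1/|t|$, which explains the exponent $\frac32$.

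\subsection{From the cubic equation to an exact solution}
There are two kinds of errors. The higher-order echoes are small but scale invariant, so they do not decay. We absorb them by solving exactly a limit problem in the thin layer. The remaining errors gain a power of $1/|t|$. We remove them by inverting the linearized cubic equation, which is a convolution equation in $\log|t|$, on a weighted space chosen to avoid its spectrum. We never need to know whether the self-similar solution is stable.

\section{Main Estimates}\label{mainest}

\subsection{The fixed point problem}
For functions on $\T\times\R$, set
\[
\cK f=\Delta^{-2}\pa_x(\chi f),\qquad \cI F(t)=\int_{-\infty}^te^{-(t-t')y\pa_x}F(t')\,dt' .
\]
Elliptic regularity gives
\begin{equation}\label{elliptic}
\|\cK f\|_{H^{m+2}(\Omega)}\les\|\pa_xf\|_{H^{m-2}(\T\times\R)},\qquad 0\le m\le2 .
\end{equation}
Given a stream function $\psi$ on $(-\infty,-\tau_0)$, let $\rho[\psi]$ solve
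\begin{equation}\label{passive}
\pa_t\rho+y\pa_x\rho+\nabla^\perp(\chi\psi)\cdot\nabla\rho=-\mu\pa_x\psi,\qquad \lim_{t\to-\infty}\|\rho(t)\|_{L^2}=0 .
\end{equation}
We split it as $\rho=\rho^{(1)}+r$, where $\rho^{(1)}=-\cI(\mu\pa_x\psi)$. The operator $\cT\psi:=\cK\rho^{(1)}$ is the Fourier multiplier in $(t,x)$ which acts on $\phi(y)e^{ik(x-ct)}$ as $T_k(c)$. Therefore $\psi=\cK\rho[\psi]$ is equivalent to
\begin{equation}\label{Phi}
\psi=\Phi(\psi):=(1-\cT)^{-1}\cK\,r[\psi].
\end{equation}

\begin{prop}[Transport]\label{P-transport}
There is $\beta_0>0$ such that, if $\|\psi\|_{\gamma,0}\le\beta_0$, then \eqref{passive} has a unique solution, and
\[
\|\rho(t)\|_{H^m}\les|t|^{m-\frac32}\|\psi\|_{\gamma,0}\quad(0\le m\le\gamma),\qquad \|\cK r\|_{\gamma,0}\les\|\psi\|_{\gamma,0}^2 .
\]
\end{prop}

We shall see that a neutral mode exists at $R=R_c$, for finitely many $k$. Let $k_*$ be the largest. To build the ancient solution we use functions of period $2\pi/k_*$ in $x$, and take $(k_*t,k_*x)$ as variables. The only effect is to replace $\cG_k$ by $k_*^{-1}\cG_{k_*k}$, and so $T_k$ by $T_{k_*k}$. We use only the positivity and the elliptic estimates of $\cG_k$. We therefore write the construction for $k_*=1$.

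\begin{prop}[Linear operator]\label{P-linear}
We have $0<R_c<\infty$. For $R<R_c$, the operator $1-\cT$ has a causal bounded inverse on $L^2(\R;H^2)$, and
\begin{equation}\label{smoothing}
\|\cT\psi\|_{\gamma,\kappa}\les\|\psi\|_{0,\kappa}.
\end{equation}
There is $\vartheta>0$ such that, for all $R<R_c$ near $R_c$, one can choose $y_0$ with the following properties.
\begin{enumerate}
\item $D\to0$ as $R\to R_c$, the principal argument satisfies $|\arg D|\ge\vartheta$, and $|\mu_0|\approx1$.
\item The norm of $(1-\cT)^{-1}$ is $\les|D|^{-41/40}$ on the modes $|k|=1$, and $\les1$ on the modes $|k|\ge2$.
\item The function $\varphi:=\Gamma_1/\Lambda_1$ satisfies $\|\varphi\|_{H^{\gamma+2}}\les1$. For $k\ge2$, we have $|\Lambda_k|\les k^{-1}$ and $\|\Gamma_k\|_{H_k^{\gamma+2}}\les k^{\gamma+1/2}$.
\end{enumerate}
\end{prop}

From now on we use the coordinates $(x-y_0t,\,y-y_0)$, in which $y_0=0$ and the equations keep their form.

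\begin{prop}[Approximate solution]\label{P-approx}
For $R<R_c$ near $R_c$ there are $b\approx|D|^{1/2}$, $|\sigma|\les1$ and a stream function $\psi^*=t^{-2}\Psi(x+\sigma\log|t|,y)$ such that, with $a_*=b|t|^{-2+i\sigma}$,
\[
\psi^*_1=-i\varphi\,a_*,\qquad \|\PP_2\psi^*\|_{\gamma,0}\les b^3,\qquad \|\PP_{\ge2}\psi^*\|_{\gamma,0}\les b^2,
\]
and $\|\Phi(\psi^*)-\psi^*\|_{0,\frac1{20}}\le C_R\,\tau_0^{-1/20}$.
\end{prop}

The main part of the derivative of $\Phi$ at $\psi^*$ is the real-linear operator $\cP=\cE L\ev$, where
\begin{gather*}
\ev\psi=i\psi_1(t,0),\qquad \cE a=2\Re\big(-i\varphi(y)a(t)e^{ix}\big),\qquad La=-2\pi\mu_0\Lambda_1\cN'a,\\
\cN'a=\cN[a,a_*,a_*]+\cN[a_*,a,a_*]+\cN[a_*,a_*,a].
\end{gather*}
Note that $\ev\cE=1$.

\begin{prop}[Cubic operator]\label{P-cubic}
The operator $L$ is bounded on $Y_\kappa(\mathbb C)$ for $\kappa\ge0$, with norm $\les1$. For each $R<R_c$ near $R_c$ there is $\kappa\in[\frac1{40},\frac1{20}]$ such that $1-L$ has a right inverse $\widetilde L$ on $Y_\kappa(\mathbb C)$ with norm $\les1$.
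\end{prop}

With this $\kappa$ and a constant $C_1$, define
\begin{gather*}
\tn{w}=\|\PP_1w\|_{0,\kappa}+b^{-\frac54}\|\PP_2w\|_{0,\kappa}+b^{-\frac12}\|\PP_{\ge3}w\|_{0,\kappa},\\
\cS=\big\{\psi:\ \tn{\psi-\psi^*}\le b^{30},\ \|\psi\|_{\gamma,0}\le C_1b\big\}.
\end{gather*}

\begin{prop}[Nonlinear interactions]\label{P-nonlinear}
Fix $C_1$. For $R<R_c$ near $R_c$ and $\psi,\psi'\in\cS$,
\[
\tn{\Phi(\psi)-\Phi(\psi')-\cP(\psi-\psi')}\le\big(Cb^{\frac1{20}}+o(1)\big)\tn{\psi-\psi'} .
\]
Here $C$ does not depend on $R$ or $\tau_0$, and $o(1)\to0$ as $\tau_0\to\infty$ with $R$ fixed.
\end{prop}

\subsection{Conclusion of proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Part (1).} Extend $\rho(0)$ by zero. Since $\int_\R k^2(k^2+(\xi-kt)^2)^{-2}dt\les1$, we have
\[
\int_\R\|\pa_xe^{-ty\pa_x}\rho(0)\|_{H^{-2}}^2\,dt\les\|\rho(0)\|_{L^2}^2 .
\]
So the stream function $\psi^{\rm free}$ of $e^{-ty\pa_x}\rho(0)$ is in $L^2_tH^2$. Extending $\psi$ and $\psi^{\rm free}$ by zero to $t<0$, the linearized equation reads $(1-\cT)\psi=\psi^{\rm free}$. Proposition \ref{P-linear} gives the bound on $\nabla U$. The dual of the displayed inequality bounds $\int_0^te^{t'y\pa_x}\pa_x(\mu\psi)\,dt'$ in $L^2$, and this gives the bound on $\rho$.

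\textbf{Part (2).} The operator $\mathcal Q=1+\cE(\widetilde L-1)\ev$ is a right inverse of $1-\cP$, and its norm for $\tn{\cdot}$ is $\les1$. Consider
\[
\Theta(\psi)=\psi^*+\mathcal Q\big[\Phi(\psi)-\psi^*-\cP(\psi-\psi^*)\big].
\]
Applying $1-\cP$ shows that a fixed point of $\Theta$ solves \eqref{Phi}. The set $\cS$ is complete for $\tn{\cdot}$, and it contains $\psi^*$ if $C_1$ is large. Take $R$ close to $R_c$, and then $\tau_0$ large. By Propositions \ref{P-approx} and \ref{P-nonlinear}, $\Theta$ is $\frac12$-Lipschitz on $\cS$ and $\tn{\Theta(\psi^*)-\psi^*}\le\frac12b^{30}$. So $\Theta$ preserves the first condition in $\cS$.

For the second condition, the same propositions give
\[
\tn{\Phi(\psi)-\psi^*}\les b^{30},\qquad \Theta(\psi)-\Phi(\psi)=\cE a\quad\text{with }\|a\|_{Y_\kappa}\les b^{30}.
\]
From $\Phi(\psi)=\cT\Phi(\psi)+\cK r$, \eqref{smoothing} and Proposition \ref{P-transport}, we get
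\[
\|\Theta(\psi)\|_{\gamma,0}\le C(b+C_1^2b^2),
\]
with $C$ independent of $C_1$. We fix $C_1\ge2C$ before choosing $R$. Then $\Theta$ maps $\cS$ to itself and has a fixed point $\psi$.

We have $\int_{-\infty}^t\|\nabla(\chi\psi)\|_{L^\infty}dt'\les b/|t|$. Integrating \eqref{passive} along characteristics gives $\|\rho(t)\|_{L^\infty}\les b/|t|$. It also shows that $\rho$ is supported within distance $O(b/\tau_0)$ of $\operatorname{supp}\mu$, where $\chi=1$. Thus $\rho$ solves \eqref{pert}. The $H^s$ bound is in Proposition \ref{P-transport}. The bounds on $U$ and on $\psi-\psi^*$ follow from $\psi\in\cS$, $\kappa\ge\frac1{40}$ and $\|\psi^*(t)\|_{H^1}\gtrsim bt^{-2}$.

\textbf{Part (3).} Let $\rho$ be the ancient solution, and pick $t_*\le-\tau_0$ with $U(t_*)\ne0$. By \eqref{energy}, $\int y\rho(t_*)<0$. Choose $c_0>0$ smaller than both $\|U(t_*)\|_{L^2}$ and $-\int y\rho(t_*)$. Choose $T$ so large that $\|\rho(t_*-T)\|_{H^s}+\|\rho(t_*-T)\|_{L^\infty}\le\epsilon/2$. This function has mean zero and compact support. Let $\rho_{\rm in}$ be a mollification of it, and let $\rho'$ be the solution with $\rho'(t_*-T)=\rho_{\rm in}$. Then
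\begin{equation}\label{weakstrong}
\frac d{dt}\|\rho'-\rho\|_{L^2}\le\|U'-U\|_{L^\infty}\|\nabla\varrho\|_{L^2}\les\|\nabla\varrho\|_{L^2}\|\rho'-\rho\|_{L^2},
\end{equation}
and $\varrho=R\ur+\rho$ is bounded in $H^1$. So $\rho'(t_*)\to\rho(t_*)$ in $L^2$ as the mollification parameter tends to zero. Both inequalities therefore hold for $\rho'$ at time $t_*$. The second persists by \eqref{energy}. It remains to shift the origin of time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Take $\gamma=\frac54$. By hypothesis, $\|\psi\|_{\gamma,0}\to0$ as $\tau_0\to\infty$. For large $\tau_0$, the function $\rho[\psi]$ is supported where $\chi=1$. So $\rho-\rho[\psi]$ is transported by $u$, and its $L^2$ norm is constant, hence zero. Thus $\psi=\Phi(\psi)$. Proposition \ref{P-transport} and the first part of Proposition \ref{P-linear} give $\|\psi\|_{\gamma,0}\le C_R\|\psi\|_{\gamma,0}^2$. Hence $\rho=0$ for $t\le-\tau_0$, and then for all $t$ by \eqref{weakstrong}.
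\end{proof}

\section{Properties of the linearized operator}\label{linear}

This section proves Proposition \ref{P-linear}. We work in the original coordinates, on the space $H_0^2(0,1)$ with the inner product $\JB{\phi,\phi'}=k^{-2}\int\Delta_k\phi\,\overline{\Delta_k\phi'}$. Note that $\JB{\cG_kf,\phi}=\int f\bar\phi$.

\begin{lemma}\label{L-T}
For $k\ge1$, $0\le m<\frac32$, $\Im c,\Im c'\ge0$ and all $R>0$,
\begin{align*}
\|T_k(c)\phi\|_{H_k^{m+2}}&\les Rk^{m-2}\|\phi\|_{H^2_k},\\
\|(T_k(c)-T_k(c'))\phi\|_{H^2_k}&\les Rk^{-1}|c-c'|\,\|\phi\|_{H_k^2}.
\end{align*}
\end{lemma}

\begin{proof}
The Fourier transform of $(y-c-i0)^{-1}$ is $2\pi ie^{-ic\xi}1_{\xi<0}$. Let $h=\mu\phi$. Then $\|\hat h\|_{L^1}\les Rk^{-3/2}\|\phi\|_{H_k^2}$ and $\|\zeta\hat h(\zeta)\|_{L^1}\les Rk^{-1/2}\|\phi\|_{H_k^2}$. The Fourier transform of $h/(y-c-i0)$ is bounded by $\|\hat h\|_{L^1}$. Its derivative in $c$ is bounded by $|\xi|\|\hat h\|_{L^1}+\|\zeta\hat h\|_{L^1}$. Now take the norms in $H_k^{m-2}$ and $H_k^{-2}$, and use \eqref{elliptic}.
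\end{proof}

The embedding $H^{13/4}(0,1)\subset H^2(0,1)$ is of trace class. By Lemma \ref{L-T} and interpolation, $T_k(c)$ is therefore continuous in trace norm on $\Im c\ge0$. It is holomorphic for $\Im c>0$ and tends to zero as $|c|\to\infty$. Let $d_k(c)=\det(1-T_k(c))$. Its zeros are the modes \eqref{mode}.

\subsection{The threshold}
Since $\|T_k\|\les Rk^{-2}$, we have $R_c>0$, and only finitely many $k$ matter for bounded $R$. As $R\to\infty$, the operator $T_1(iR\lambda)$ converges to $\lambda^{-1}\cG_1\ur'$ in trace norm, locally uniformly in $\Re\lambda>0$. The operator $\cG_1\ur'$ is self-adjoint, with quadratic form $\int\ur'|\phi|^2$. By (b) it has a positive eigenvalue. Hurwitz's theorem shows that $d_1$ has a zero for large $R$, so $R_c<\infty$.

By compactness, some $d_k$ has a zero at $R=R_c$. By Hurwitz's theorem again, all such zeros are real.

For $R<R_c$, the function $(1-T_k(c))^{-1}$ is bounded and holomorphic in the upper half-plane, uniformly in $k$. By the Paley--Wiener theorem it defines the causal inverse of $1-\cT$. In the same way, Lemma \ref{L-T} gives \eqref{smoothing}.

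Now let $k_*=1$. The inverses for $k\ge2$ remain bounded as $R\to R_c$. We have $|\cG_k\delta_c(c)|\les k^{-1}$ and $\|\cG_k\delta_c\|_{H_k^{m+2}}\les k^{m+1/2}$ for $0\le m<\frac32$. Together with Lemma \ref{L-T}, these give the claims about $k\ge2$ in Proposition \ref{P-linear}.

\subsection{The dispersion function}
Let $k=1$ and let $c$ be real. Put $e=\cG_1\delta_c$, so that $\JB{\phi,e}=\phi(c)$, and put $e=0$ if $c\notin(0,1)$. The Plemelj formula gives
\[
T_1(c)=T^{\rm pv}(c)+\pi\mu(c)\JB{\cdot,e}e,\qquad \JB{T^{\rm pv}\phi,\phi}=\frac1i\,{\rm p.v.}\!\int\frac{\mu|\phi|^2}{y-c}\,dy .
\]
So $T^{\rm pv}$ is skew-adjoint. Hence $B=(1-T^{\rm pv})^{-1}$ has norm at most $1$, and $d^{\rm pv}=\det(1-T^{\rm pv})$ satisfies $|d^{\rm pv}|\ge1$. Define
\[
D(c)=1-\pi\mu(c)\JB{Be,e}.
\]
This function is Lipschitz in $c$, uniformly in $R\le R_c$. The formulas for a rank-one perturbation give
\begin{equation}\label{rankone}
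d_1=D\,d^{\rm pv},\qquad (1-T_1)^{-1}=B+\frac{\pi\mu(c)}{D(c)}\JB{B\,\cdot,e}Be .
\end{equation}
In particular $\Gamma_1=Be/D(y_0)$, and $D(y_0)$ is the number $D$ in \eqref{defD}. Let $M=\sup_{c\in\R}|D(c)|^{-1}$. Then $M\to\infty$ as $R\to R_c$, and the norm of $(1-\cT)^{-1}$ on the modes $|k|=1$ is $\les M$.

\begin{lemma}\label{L-good}
There is $\vartheta>0$ such that, for all $R<R_c$ near $R_c$, some real $c$ satisfies $|D(c)|^{-1}\ge M^{40/41}$ and $|\arg D(c)|\ge\vartheta$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of real zeros of $d_1$ at $R=R_c$. It is compact. It has measure zero, because $d_1$ is bounded, holomorphic and not identically zero.

The Rudin--Carleson theorem \cite{Rudin,Carleson} states that a continuous function on a closed null subset of the circle extends to a function that is holomorphic in the disc and continuous on its closure. So there is a bounded holomorphic function $w$ on the upper half-plane, continuous up to the real axis, which equals $d^{\rm pv}|_{R=R_c}$ on $Z$.

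For $R<R_c$, the function $f=w/d_1$ is bounded and holomorphic. We have $|f(i)|\les1$, and $|f|\les|D|^{-1}$ on $\R$. The set $S=\{c:|D(c)|^{-1}\ge M^{40/41}\}$ lies in any given neighborhood of $Z$ when $R$ is close to $R_c$. Hence $fD\to1$ uniformly on $S$.

Let $p=42$ and $\vartheta=\pi/(4p)$, and suppose that $|\arg D|<\vartheta$ on $S$. Then $\Re f^p\ge\frac12|D|^{-p}$ on $S$. Since $D$ is Lipschitz, $|D|^{-1}\ge M/2$ on an interval of length $\gtrsim M^{-1}$. The Poisson formula gives
\[
1\gtrsim\Re f(i)^p=\frac1\pi\int_\R\frac{\Re f(c)^p}{1+c^2}\,dc\ge C^{-1}M^{41}-CM^{42\cdot40/41}.
\]
This is false for large $M$.
\end{proof}

We take this point as $y_0$. Then $\pi\mu_0\JB{Be,e}=1-D\to1$, so both $|\mu_0|$ and $|\JB{Be,e}|$ are comparable to $1$. Moreover $\varphi=Be/\JB{Be,e}$, and $Be=e+T^{\rm pv}Be$ is bounded in $H^{\gamma+2}$. This proves Proposition \ref{P-linear}.

\subsection{Slowly varying sources}
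Pass to the moving frame, and write $T(0)$ for the operator which acts on the mode $k\ge1$ as $T_k(0)$. By Lemma \ref{L-T}, the function $(T_k(c)-T_k(0))/c$ is bounded and holomorphic in the upper half-plane. Multiplication by $c$ corresponds to $i\pa_t/k$. Therefore
\begin{equation}\label{slow}
\|(\cT-T(0))\psi\|_{0,\kappa}\les\|\pa_x^{-1}\pa_t\psi\|_{0,\kappa}.
\end{equation}
Given $n(t,x)$, let $\psi^n$ be the stream function with $\psi^n_k=-n_k\Gamma_k/(ik)$. By \eqref{defGamma}, $(1-T(0))\psi^n=\cK(n\delta_0)$. Hence
\begin{equation}\label{static}
(1-\cT)^{-1}\cK(n\delta_0)-\psi^n=(1-\cT)^{-1}(\cT-T(0))\psi^n .
\end{equation}

\section{Transport Estimates}\label{transport}

We need the same estimates for \eqref{passive} and for its thin-layer limit. A \emph{field} is a pair $W=(U,h)$ of real functions on $(-\infty,-\tau_0)\times\T\times\R$, with zero average in $x$, where $U$ is a divergence-free vector field. We write $U=\sum_{l\ne0}\int\tilde U_l(t,\zeta)e^{i(lx+\zeta y)}d\zeta$, and likewise for $h$. Multiples of $\delta(\zeta)$ are allowed. Set
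\begin{multline*}
\|W\|_{m,\kappa}=\sup_{\tau\ge\tau_0}\tau^{\frac32}(\tau/\tau_0)^\kappa\Big\|\int\Big(|l|^{\frac12}\JB{l,\zeta}^m\|\tilde U_l(\cdot,\zeta)\|_{L^2(-\infty,-\tau)}\\
+|l|^{-\frac12}\JB{l,\zeta}^{m+1}\|\tilde h_l(\cdot,\zeta)\|_{L^2(-\infty,-\tau)}\Big)d\zeta\Big\|_{\ell^2_l}.
\end{multline*}
The two examples are
\[
W[\psi]=(\nabla^\perp(\chi\psi),\mu\pa_x\psi),\qquad W[g]=((0,g),\mu_0g)\quad\text{for }g=g(t,x).
\]
By the Cauchy--Schwarz inequality in $\zeta$ in the first case, and directly in the second,
\begin{equation}\label{fields}
\|W[\psi]\|_{m,\kappa}\les\|\psi\|_{m,\kappa},\qquad \|W[g]\|_{m,\kappa}\les\|g\|_{Y_\kappa(H^{m+1/2}(\T))}.
\end{equation}
We study
\begin{equation}\label{general}
\pa_t\rho+y\pa_x\rho+U\cdot\nabla\rho=-h,\qquad \lim_{t\to-\infty}\|\rho(t)\|_{L^2}=0 .
\end{equation}
Densities are measured at the scale of the layer. Let $A=\JB{k,k+\xi/t}\approx\JB{k,\xi/t}$ and $\|f(t)\|_{(m)}=\|A^m\hat f\|_{\ell^2_kL^2_\xi}$. Define
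\begin{align*}
[f]_{m,\kappa}&=\sup_{t\le-\tau_0}|t|^{\frac32}(|t|/\tau_0)^\kappa\|f(t)\|_{(m)},\\
[F]'_{m,\kappa}&=\sup_{\tau\ge\tau_0}\tau^{\frac32}(\tau/\tau_0)^\kappa\int_{-2\tau}^{-\tau}\|F(t)\|_{(m)}dt .
\end{align*}
In this section we omit the index $\kappa$ when it is zero. Along the free flow, $\xi+kt$ is constant. So between two times $t'<t<0$, the weight $A$ increases by a factor between $1$ and $t'/t$. Consequently
\begin{equation}\label{free}
[\cI F]_{m,\kappa}\les[F]'_{m,\kappa}\qquad\text{for }m<\tfrac32+\kappa .
\end{equation}

\begin{lemma}[Products]\label{L-prod}
Let $\gamma'\in\{\frac98,\gamma\}$. Then
\begin{align}
[U\cdot\nabla f]'_{m-1,\kappa}&\les\|W\|_{\gamma'}\,[f]_{m,\kappa},&&-1\le m\le\gamma'+1,\label{prod1}\\
[U\cdot\nabla f]'_{m-1,\kappa}&\les\|W\|_{0,\kappa}\,[f]_{m+\frac18},&&m\in\{0,1\}.\label{prod2}
\end{align}
Moreover, $\|[A^\gamma,U\cdot\nabla]f\|_{L^2}\le\omega(t)\|f\|_{(\gamma)}$ with $\int_{-2\tau}^{-\tau}\omega\,dt\les\|W\|_\gamma$.
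\end{lemma}

\begin{proof}
Let $\mathfrak h^p$ be the space of sequences with $\JB k^pu_k\in\ell^2$. The one-dimensional Sobolev product rule says that
\begin{equation}\label{conv}
\mathfrak h^p*\mathfrak h^q\subset\ell^2\qquad\text{if }p,q\ge0,\ p+q>\tfrac12 .
\end{equation}
Put $\alpha^{(p)}_l=\int\JB{l,\zeta}^p|\tilde U_l|d\zeta$ and $f_k^{(p)}=\|A^p\hat f_k\|_{L^2_\xi}$. By Minkowski's inequality,
\[
\int_{-2\tau}^{-\tau}|t|\,\|\alpha^{(p)}\|_{\mathfrak h^{1/2+q-p}}\,dt\les(\tau/\tau_0)^{-\kappa}\|W\|_{q,\kappa}\qquad(0\le p\le q).
\]
Also $\|f^{(p)}\|_{\mathfrak h^{m-p}}\le\|f\|_{(m)}$ for $p\le m$. A derivative costs a factor $C|t|A$. Let $A'$ be the weight at the frequency $(k-l,\xi-\zeta)$ of $f$, so that $|A-A'|\les\JB{l,\zeta}$.

For $m\ge1$ we have $A^{m-1}\les A'^{m-1}+\JB{l,\zeta}^{m-1}$. This leads to the convolutions $\alpha^{(0)}*f^{(m)}$ and $\alpha^{(m-1)}*f^{(1)}$, which \eqref{conv} controls. For $|m|\le1$, write $U\cdot\nabla f=\nabla\cdot(Uf)$, and use $A^m\les A'^m\JB{l,\zeta}$ and $\alpha^{(1)}\in\ell^1$. This proves \eqref{prod1}.

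For \eqref{prod2}, apply \eqref{conv} with $p=\frac12$ and $q=\frac18$ to $\alpha^{(0)}*f^{(m)}$, using the divergence form when $m=0$.

Finally, $|A^\gamma-A'^\gamma|\les\JB{l,\zeta}A'^{\gamma-1}+\JB{l,\zeta}^\gamma$. The commutator is thus bounded through $\alpha^{(1)}*f^{(\gamma)}$ and $\alpha^{(\gamma)}*f^{(1)}$. In both cases \eqref{conv} applies with $p+q=\gamma-\frac12>\frac12$.
\end{proof}

For $f=\cI F$ and $k\ne0$, we define the vertical integral of $f_k$ by
\[
n_k[f](t)=\int_{-\infty}^t\hat F_k(t',k(t-t'))\,dt' .
\]
Formally this is $\hat f_k(t,0)$. We set $n_0=0$.

\begin{lemma}[Free flow]\label{L-free}
For $f=\cI F$,
\begin{align}
\|\pa_xf\|_{Y_\kappa(H^{m-2})}+\|n[f]\|_{Y_\kappa(H^{m-1/2})}&\les[F]'_{m-1,\kappa},&&m\in\{0,\gamma\},\label{kato1}\\
\|f_k\|_{Y_\kappa(H^{-j})}+\|n_k[f]\|_{Y_\kappa}&\les[F]'_{-j,\kappa},&&j,k\in\{1,2\}.\label{kato2}
\end{align}
If $J=[-2\tau,-\tau]$ and $m\ge0$, then
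\begin{equation}\label{dual}
\sup_{t\in J}\|\cI(h1_J)(t)\|_{(m+1)}\les\tau^{-\frac32}(\tau/\tau_0)^{-\kappa}\|W\|_{m,\kappa}.
\end{equation}
Consequently $\rho^{(1)}=-\cI h$ satisfies $[\rho^{(1)}]_{1,\kappa}\les\|W\|_{0,\kappa}$, and $[\rho^{(1)}]_{\gamma'}\les\|W\|_{\gamma'}$ for $\gamma'\in\{\frac98,\gamma\}$.
\end{lemma}

\begin{proof}
By Minkowski's inequality it suffices to treat the source at one time $t'$, and to estimate the output in $L^2(t',0)$. We claim that
\[
\int_{t'}^0\frac{k^2\,dt}{\JB{k,\xi-k(t-t')}^{4-2m}}\les\JB{k,\xi/t'}^{2m-2}.
\]
If $|\xi|\le2|kt'|$, integrate over $\R$ to get $|k|^{2m-2}$. Otherwise the integral is $\les|t'|k^2|\xi|^{2m-4}\les|\xi/t'|^{2m-2}$. The same two cases give $\int_{t'}^0\JB{\xi-k(t-t')}^{-2j}dt\les\JB{\xi/t'}^{-2j}$ for $j,k\in\{1,2\}$. For $n$, we use
\[
\int_{t'}^0|\hat F_k(t',k(t-t'))|^2dt\le|k|^{-1}\int_{|\xi|\le|kt'|}|\hat F_k(t',\xi)|^2d\xi,
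\]
and the fact that $A\approx|k|$ on this range. This proves \eqref{kato1} and \eqref{kato2}.

The Fourier transform of $\cI(h1_J)$ is
\[
2\pi\int_{-2\tau}^t\tilde h_k(t',\xi+k(t-t'))\,dt' .
\]
Use $\zeta=\xi+k(t-t')$ as the variable of integration. Then $A\les\JB{k,\zeta}$, and for fixed $\zeta$ the map $\xi\mapsto t'$ has derivative $1/k$. Minkowski's inequality in $\zeta$ gives \eqref{dual}. The last assertions follow by summing over dyadic intervals $J$, as in \eqref{free}.
\end{proof}

Let $\cB_Wf=-\cI(U\cdot\nabla f)$. We write $\cB$ when the field is clear.

\begin{lemma}[Full flow]\label{L-full}
Let $\|W\|_\gamma,\|W'\|_\gamma\le\beta$, with $\beta$ small. Then \eqref{general} has a unique solution $\rho$. The functions $r=\rho-\rho^{(1)}=\cB\rho$ and $F=-U\cdot\nabla\rho$ satisfy
\begin{gather}
[\rho]_\gamma\les\beta,\qquad [r]_{\frac98}\les\beta^{\frac{11}{10}},\qquad [F]'_{\gamma-1}\les\beta^2,\label{full1}\\
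[r-r']_{0,\kappa}+[F-F']'_{-1,\kappa}\les\beta\,\|W-W'\|_{0,\kappa}.\label{full2}
\end{gather}
Here $r'$ and $F'$ are associated with $W'$.
\end{lemma}

\begin{proof}
The flow of $(y,0)+U$ is Lipschitz and preserves the $L^2$ norm, which gives uniqueness. By the commutator bound in Lemma \ref{L-prod}, it multiplies $\|\cdot\|_{(\gamma)}$ by at most $C(t'/t)^{\gamma+C\beta}$ between the times $t'<t$. We take $\beta$ so small that $\gamma+C\beta<\frac32$.

Let $J=[-2\tau,-\tau]$ be a dyadic interval, and let $\rho_J$ be the solution with source $-h1_J$. On $J$, the function $\rho_J+\cI(h1_J)$ is transported with source $U\cdot\nabla\cI(h1_J)$. So \eqref{dual} and \eqref{prod1}, the latter with $m=\gamma+1$, give $\|\rho_J\|_{(\gamma)}\les\beta\tau^{-3/2}$ on $J$. At later times, $\|\rho_J(t)\|_{(\gamma)}\les\beta\tau^{-3/2}(\tau/|t|)^{\gamma+C\beta}$. Summing over $J$ constructs $\rho$ and gives $[\rho]_\gamma\les\beta$.

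The bound on $F$ follows from \eqref{prod1}, and then \eqref{free} gives $[r]_0\les\beta^2$. We interpolate this with $[r]_\gamma\les\beta$, using $1-\frac9{8\gamma}\ge\frac1{10}$.

Finally, with $\delta$ denoting differences,
\[
(\pa_t+y\pa_x+U\cdot\nabla)\delta r=-U\cdot\nabla\delta\rho^{(1)}-\delta U\cdot\nabla\rho' .
\]
By Lemmas \ref{L-prod} and \ref{L-free}, the right side is $\les\beta\|\delta W\|_{0,\kappa}$ in $[\cdot]'_{0,\kappa}$. This bounds $\delta r$. The bound on $\delta F=-U\cdot\nabla\delta\rho-\delta U\cdot\nabla\rho'$ follows from Lemma \ref{L-prod} with $m=0$.
\end{proof}

Since $r=\cI F$, Proposition \ref{P-transport} follows from \eqref{full1}, \eqref{kato1} and \eqref{elliptic}.

We next expand the two lowest modes. Let
\[
\ob f_\kappa=\sum_{k=1,2}\big(\|f_k\|_{Y_\kappa(H^{-2})}+\|n_k[f]\|_{Y_\kappa}\big),
\]
and define
\[
r^{(2)}(W^1,W^2)=\cB_{W^2}\rho^{(1)}[W^1],\qquad r^{(3)}(W^1,W^2,W^3)=\cB_{W^3}r^{(2)}(W^1,W^2).
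\]
Iterating $r=\cB(\rho^{(1)}+r)$ gives
\begin{equation}\label{expansion}
r=r^{(2)}(W,W)+r^{(3)}(W,W,W)+r^{(4)},\qquad r^{(4)}=\cB^2r .
\end{equation}

\begin{lemma}[Expansion]\label{L-exp}
The multilinear maps $r^{(2)}$ and $r^{(3)}$ are bounded in $\ob\cdot_\kappa$ when any one argument is measured in $\|\cdot\|_{0,\kappa}$ and the others in $\|\cdot\|_{9/8}$. This remains true with $H^{-1}$ in place of $H^{-2}$. Under the assumptions of Lemma \ref{L-full},
\[
\ob{r^{(4)}}_0\les\beta^{\frac{31}{10}},\qquad \ob{r^{(4)}-r'^{(4)}}_\kappa\les\beta^{\frac{21}{10}}\|W-W'\|_{0,\kappa}.
\]
\end{lemma}

\begin{proof}
We follow the index $m$ through each composition. By Lemma \ref{L-prod} and \eqref{free}, an operator $\cB$ lowers it by $1$ if its field is measured in $\|\cdot\|_{9/8}$, and by $\frac98$ if its field is measured in $\|\cdot\|_{0,\kappa}$. The function $\rho^{(1)}$ has index $\frac98$ in the first case and $1$ in the second. Wherever the weak norm is placed, the last source is therefore bounded in $[\cdot]'_{-1,\kappa}$, and \eqref{kato2} applies.

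The same count, starting from $[r]_{9/8}\les\beta^{11/10}$, bounds $\cB^2r$, $(\delta\cB)\cB r$ and $\cB(\delta\cB)r$. The remaining term in the difference is $\cB^2\delta r$. By \eqref{full2} and \eqref{prod1}, its last source is $\les\beta^3\|\delta W\|_{0,\kappa}$ in $[\cdot]'_{-2,\kappa}$. We conclude by \eqref{kato2} with $j=2$.
\end{proof}

We also record the formulas behind these terms. Let $\tilde v$ be the vertical component of $\tilde U$, and let $\xi'=\xi+k(t-t')$. Then
\begin{equation}\label{duhamel}
\begin{aligned}
\hat\rho^{(1)}_k(t,\xi)&=-2\pi\int_{-\infty}^t\tilde h_k(t',\xi')\,dt',\\
\widehat{\cB f}_k(t,\xi)&=-i\sum_{l\ne0}\int_{-\infty}^t\!\int\Big(\xi'-\frac{k\zeta}l\Big)\tilde v_l(t',\zeta)\,\hat f_{k-l}(t',\xi'-\zeta)\,d\zeta\,dt' .
\end{aligned}
\end{equation}

\section{The self-similar critical layer}\label{layer}

This section proves Proposition \ref{P-approx}.

\subsection{The layer problem}
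We look for $g(t,x)$, with zero average in $x$, such that
\begin{equation}\label{layereq}
\pa_t\rho+y\pa_x\rho+g\,\pa_y\rho=-\mu_0g,\qquad g_k=-\Lambda_kn_k[r]\quad(k\ne0).
\end{equation}
The first equation is \eqref{general} for the field $W[g]$. We call $g$ \emph{self-similar} if $g=t^{-2}G(x+\sigma\log|t|)$. In that case, scaling and uniqueness show that $\rho$ and $r$ have the form $|t|^{-1}P(x+\sigma\log|t|,|t|y)$, and that $n[r]$ is self-similar with the same $\sigma$.

\begin{lemma}\label{L-layer}
For $R<R_c$ near $R_c$, problem \eqref{layereq} has a self-similar solution with $g_1=b|t|^{-2+i\sigma}$, $b\approx|D|^{1/2}$ and $|\sigma|\les1$. It satisfies $\|n[r]\|_{Y_0(H^{\gamma-1/2})}\les b^2$ and $\|n_2[r]\|_{Y_0}\les b^3$.
\end{lemma}

\begin{proof}
\emph{Step 1: the higher modes.} Fix $\sigma$ and a small $b$, and let $g_1=a_*=b|t|^{-2+i\sigma}$. Consider the map that sends $\PP_{\ge2}g$ to the function with modes $-\Lambda_kn_k[r]$, $|k|\ge2$. Recall that $|\Lambda_k|\les|k|^{-1}$. By Lemma \ref{L-full} and \eqref{kato1}, this map preserves a ball of radius $Cb^2$ in the self-similar part of $Y_0(H^{\gamma+1/2})$. On that ball it is $Cb$-Lipschitz for the norm of $Y_0(H^{1/2})$. So it has a unique fixed point there.

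The profile $G$ and the profile of $n[r]$ depend continuously on $(b,\sigma)$, in $H^{1/2}$ and $H^{-1/2}$ respectively. Indeed, let $(b_j,\sigma_j)$ converge. Along a subsequence the profiles $G_j$ converge in $H^{1/2}$, so $g_j$ converges in $Y_{-1/4}(H^{1/2})$. We pass to the limit by \eqref{full2} and \eqref{kato1} with $\kappa=-\frac14$, and uniqueness identifies the limit.

\emph{Step 2: the two lowest modes.} For the field $W[\PP_1g]$, formula \eqref{duhamel} gives
\[
\hat\rho^{(1)}_1(t,\xi)=-2\pi\mu_0\,a_*(t+\xi)1_{\xi<0},\qquad \hat\rho^{(1)}_{-1}(t,\xi)=-2\pi\mu_0\,\overline{a_*(t-\xi)}\,1_{\xi>0}.
\]
Hence $\hat r^{(2)}_2(t,\xi)=0$ for $\xi\ge0$. For $z>0$,
\[
\hat r_0^{(2)}(t,z)=2\pi i\mu_0z\int_0^\infty a_*(t-z')\,\overline{a_*(t-z'-z)}\,dz' .
\]
One more use of \eqref{duhamel} shows that, for this field,
\[
n_2[r^{(2)}]=0,\qquad n_1[r^{(3)}]=2\pi\mu_0\,\cN[a_*,a_*,a_*]=2\pi\mu_0b^2I(\sigma)\,a_* .
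\]
Now return to the full $g$, and use \eqref{expansion} and Lemma \ref{L-exp}. Every other term in $n_2[r]$ is $O(b^3)$, so $g_2=O(b^3)$. A quadratic contribution to $n_1[r]$ involves either the modes $-1$ and $2$, or two modes with $|k|\ge2$. It is therefore $O(b^4)$. So are the cubic terms that contain $\PP_{\ge2}g$. Hence
\[
n_1[r]=2\pi\mu_0b^2\big(I(\sigma)+O(b^{\frac1{10}})\big)a_* .
\]

\emph{Step 3: the choice of $(b,\sigma)$.} By \eqref{defD}, the remaining equation $g_1=-\Lambda_1n_1[r]$ is
\begin{equation}\label{bsigma}
2b^2\big(I(\sigma)+O(b^{\frac1{10}})\big)=-\frac D{1-D}.
\end{equation}
The left side is continuous in $(b,\sigma)$. The argument of the right side lies in $[-\pi+\frac\vartheta2,\pi-\frac\vartheta2]$. By Lemma \ref{L-I}, $I$ does not vanish, and we can fix $\sigma_1$ with $\pm\arg I(\pm\sigma_1)>\pi-\frac\vartheta4$.

Take logarithms in \eqref{bsigma} on the rectangle $|\sigma|\le\sigma_1$, $K^{-1}\le b|D|^{-1/2}\le K$, where $K$ is a large constant. For small $D$, the real part of the difference of the two sides has opposite signs on the two edges where $b$ is constant. The imaginary part has opposite signs on the edges $\sigma=\pm\sigma_1$. The Poincar\'e--Miranda theorem gives a solution.
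\end{proof}

Denote this solution by $g,\rho^0,r^0$, and put $n=n[r^0]$ and $U^0=(0,g)$. We define
\[
\psi^*=\psi^n,\qquad\text{that is,}\qquad \psi^*_k=-\frac{n_k\Gamma_k}{ik}.
\]
Then $\pa_x\psi^*(t,x,0)=g(t,x)$. Proposition \ref{P-linear}(3) and Lemma \ref{L-layer} give all the claims of Proposition \ref{P-approx} except the last one.

\subsection{The residual}
In this subsection constants may depend on $R$. Let $U^*=\nabla^\perp(\chi\psi^*)$, $\rho^*=\rho[\psi^*]$ and $r^*=r[\psi^*]$. Since $\gamma>1$, self-similarity gives $\|U^*(t)\|_{W^{1,\infty}}+\|g(t)\|_{W^{1,\infty}}\les t^{-2}$.

\emph{Step 1: localization.} Along a characteristic $(X,Y)$ of the layer problem which ends at $(t,x,y)$, we have $|Y-y|\le C/|t|$. The function $p=\pa_x^{-1}g$ satisfies $|\pa_tp|\les|t|^{-3}$. When $|y|\ge2C/|t|$, we may write
\[
g=\frac d{dt}\Big(\frac{p}{Y}\Big)-\frac{\pa_tp}{Y}+\frac{pg}{Y^2}
\]
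along the characteristic. Integrating, we obtain $|\rho^0(t,x,y)|\les|y|^{-1}t^{-2}$; for smaller $|y|$ this follows from $|\rho^0|\les|t|^{-1}$.

Let $\eta$ be a smooth function which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Then $\eta(|t|^{1/2}y)\rho^0$ is $O(|t|^{-7/4})$ in $L^2$ and $O(|t|^{-3/2})$ in $\|\cdot\|_{(\gamma)}$. By interpolation it is $O(|t|^{-3/2-1/20})$ in $\|\cdot\|_{(1)}$. The vertical component of $U^*-U^0$ is $O(t^{-2}\min\{1,|y|\})$, and the horizontal one is $O(t^{-2})$. Treating the regions $|y|\le2|t|^{-1/2}$ and $|y|>2|t|^{-1/2}$ separately, we get
\begin{equation}\label{res1}
\|(U^*-U^0)\cdot\nabla\rho^0\|_{L^2}\les|t|^{-\frac52-\frac1{20}}.
\end{equation}

\emph{Step 2: comparison of the densities.} Let
\[
H=\frac{\mu\psi^*-\mu_0\pa_x^{-1}g}{y}=\int_0^1\big(\pa_y(\mu\psi^*)\big)(t,x,\theta y)\,d\theta .
\]
Then $\|H\|_{H^1}\les t^{-2}$. Also $\pa_tH=|t|^{-1}(2-\sigma\pa_x)H$ and $y\pa_xH=\mu\pa_x\psi^*-\mu_0g$. Therefore
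\[
(\pa_t+y\pa_x+U^*\cdot\nabla)(\rho^*-\rho^0+H)=\pa_tH+U^*\cdot\nabla H-(U^*-U^0)\cdot\nabla\rho^0 .
\]
With \eqref{res1}, this gives $\|\rho^*-\rho^0\|_{L^2}\les|t|^{-3/2-1/20}$. Next,
\[
r^*-r^0=-\cI\big(U^*\cdot\nabla(\rho^*-\rho^0)+(U^*-U^0)\cdot\nabla\rho^0\big).
\]
So \eqref{prod1} with $m=0$, \eqref{res1} and \eqref{kato1} yield
\begin{equation}\label{res2}
\|\pa_x(r^*-r^0)\|_{Y_{1/20}(H^{-2})}\les\tau_0^{-1/20}.
\end{equation}

\emph{Step 3: the layer is a point source.} Write
\[
\hat r^0_k=|t|^{-2+ik\sigma}P_k(\xi/|t|),\qquad \widehat{(-g\pa_y\rho^0)}_k=|t|^{-3+ik\sigma}Q_k(\xi/|t|).
\]
Both $P$ and $Q$ belong to $\ell^2L^2$. The equation for $r^0$ becomes
\[
(\lambda-k)P_k'(\lambda)+(2-ik\sigma)P_k(\lambda)=Q_k(\lambda).
\]
For $k\ne0$, the norms $c_k=\|P_k'\|_{L^2(-1/2,1/2)}$ are therefore square summable, and
\[
|\hat r_k^0(t,\xi)-n_k(t)|\le c_k\,t^{-2}|\xi/t|^{1/2}\qquad\text{for }|\xi|\le|t|/2 .
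\]
On this range we use $\int k^2|\xi|(k^2+\xi^2)^{-2}d\xi=1$. For $|\xi|>|t|/2$ we use $k^2(k^2+\xi^2)^{-2}\le\xi^{-2}$, together with $\|r^0\|_{L^2}\les|t|^{-3/2}$ and $\|n\|_{L^2(\T)}\les t^{-2}$. The result is
\begin{equation}\label{res3}
\|\pa_x(r^0-n\delta_0)\|_{H^{-2}}\les|t|^{-5/2}.
\end{equation}

\emph{Step 4: conclusion.} By \eqref{static},
\[
\Phi(\psi^*)-\psi^*=(1-\cT)^{-1}\big[\cK(r^*-n\delta_0)+(\cT-T(0))\psi^*\big].
\]
The first term in the bracket is bounded by \eqref{res2}, \eqref{res3} and \eqref{elliptic}. The second is bounded by \eqref{slow}, because $\pa_t\psi^*=|t|^{-1}(2-\sigma\pa_x)\psi^*$. Both are $O(\tau_0^{-1/20})$ in $\|\cdot\|_{0,1/20}$. This proves Proposition \ref{P-approx}.

\section{Estimate of Nonlinear interactions}\label{nonlinear}

This section proves Proposition \ref{P-nonlinear}. Throughout, $o(1)$ refers to the limit $\tau_0\to\infty$ with $R$ fixed.

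\subsection{Interactions of the critical mode}
The perturbations of $\psi^*$ have no regularity in time. We must check that the cubic term nevertheless sees only their value at $y=0$.

\begin{lemma}\label{L-crit}
Let $w=\PP_1w$ with $\|w\|_{0,\kappa}\le1$. Let $f^{(2)}$ and $f^{(3)}$ be the derivatives of $r^{(2)}(W,W)$ and $r^{(3)}(W,W,W)$ at $W[\PP_1\psi^*]$, in the direction $W[w]$. Then, uniformly in $w$,
\begin{equation}\label{crit1}
\|f^{(2)}_2\|_{Y_\kappa(H^{-2})}+\big\|f^{(3)}_1-2\pi\mu_0(\cN'\ev w)\,\delta_0\big\|_{Y_\kappa(H^{-2})}=o(1),
\end{equation}
and
\begin{equation}\label{crit2}
\big\|(1-\cT)^{-1}\cK\,\PP_1f^{(3)}-\cP w\big\|_{0,\kappa}=o(1).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: truncation.} Restrict both fields to the frequencies $|\zeta|\le Z$. The field $W[w]$ changes by $O(Z^{-1/2})$ in $\|\cdot\|_{0,\kappa}$, by the Cauchy--Schwarz inequality. The change in $W[\PP_1\psi^*]$ tends to zero in $\|\cdot\|_{9/8,0}$ as $Z\to\infty$. The same norms control the changes in the values at $y=0$. By the $H^{-1}$ bound in Lemma \ref{L-exp}, the output frequencies $|\xi|>Z$ contribute $O(Z^{-1})$ to \eqref{crit1}.

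All these bounds are uniform in $\tau_0$. So it suffices to treat truncated fields and $|\xi|\le Z$, for fixed $Z$, and to let $\tau_0\to\infty$.

\emph{Step 2: the cubic term.} Apply \eqref{duhamel} three times. For fields $W^1,W^2,W^3$ with modes $l_j=\pm1$, the function $\hat r^{(3)}_1(t,\xi)$ equals
\[
2\pi\sum_{l_1+l_2+l_3=1}\int\!\!\iint_{t_1<t_2<t_3<t}m_2m_3\,\tilde h^1_{l_1}(t_1,\zeta_1)\,\tilde v^2_{l_2}(t_2,\zeta_2)\,\tilde v^3_{l_3}(t_3,\zeta_3)\,dt_2\,dt_3\,d\zeta .
\]
Here $d\zeta=d\zeta_1d\zeta_2d\zeta_3$, the time $t_1$ is determined by
\[
l_1(t-t_1)+l_2(t-t_2)+l_3(t-t_3)=\zeta_1+\zeta_2+\zeta_3-\xi=O(Z),
\]
and
\[
m_3=t-t_3+O(Z),\qquad m_2=t-t_3+(1-l_3)(t_3-t_2)+O(Z).
\]
In $f^{(3)}$, one of the three factors comes from $w$. Call its time $t'$. The other two are $|t_j|^{-2\pm i\sigma}$ times fixed integrable functions of $\zeta_j$. For fixed $\xi$ and $\zeta$, we take $t'$ as one of the two variables of integration and integrate out the other. This gives an integral operator acting on $w$, with a kernel depending on $(t,t')$.

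Consider first $(l_1,l_2,l_3)=(-1,1,1)$. Then $t_1=t_2+t_3-t+O(Z)$, and $m_2,m_3=t-t_3+O(Z)$. If we drop all the terms $O(Z)$, we get the integral \eqref{defN} with $z=t-t_3$, and its kernel is $O(|t'|^{-1})$. The terms $O(Z)$ have three effects:
\begin{itemize}
\item they change $m_2m_3$ by $O_Z(|t_3|)$;
\item they change the explicit factors by the relative amount $O_Z(|t|^{-1})$;
\item they move the ends of the interval of integration by $O(Z)$, and the integrand there is $O_Z(|t'|^{-2})$.
\end{itemize}
The constraint $t_1<t_2$ is affected only when $t-t_3=O(Z)$, and then $m_2m_3=O_Z(1)$. In all, the kernel changes by $O_Z(|t|^{-1}|t'|^{-1})$. Once the terms $O(Z)$ are dropped, the integrals in $\zeta$ give the values of the fields at $y=0$. This produces $2\pi\mu_0\cN'\ev w$, up to the error of Step 1.

For $(l_1,l_2,l_3)=(1,-1,1)$, both $t-t_3$ and $t_2-t_1$ are $O(Z)$. For $(1,1,-1)$, all the times are within $O(Z)$ of $t$. In both cases $m_2,m_3=O(Z)$, and the whole kernel is $O_Z(|t|^{-1}|t'|^{-1})$.

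\emph{Step 3: the quadratic term.} In $\hat r^{(2)}_2$ we have $l_1=l_2=1$, so $(t-t_1)+(t-t_2)=O(Z)$. The kernel is $O_Z(t^{-2})$ and is supported in $t-t'=O(Z)$. It obeys the same bound.

A kernel of size $|t|^{-1}|t'|^{-1}$ on $t'<t$ has norm $O(\tau_0^{-1})$ on $Y_\kappa$. This proves \eqref{crit1}.

\emph{Step 4: the response.} By \eqref{crit1}, \eqref{elliptic} and \eqref{static}, the bound \eqref{crit2} reduces to $\|(\cT-T(0))\cE L\ev w\|_{0,\kappa}=o(1)$. By \eqref{Lconv} below, $L$ is a convolution in $\log|t|$ with integrable kernels. Approximate these kernels in $L^1$ by functions in $C_c^\infty(0,\infty)$. For the approximating operator $L'$, the map $\pa_tL'$ has norm $O(\tau_0^{-1})$ on $Y_\kappa$. So \eqref{slow} completes the proof.
\end{proof}

\subsection{Treatment of the remaining terms}
Let $\psi,\psi'\in\cS$ and $w=\psi-\psi'$. By homogeneity of the estimates we may argue as if $\tn w=1$, so that
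\[
\|\PP_1w\|_{0,\kappa}\le1,\qquad\|\PP_2w\|_{0,\kappa}\le b^{\frac54},\qquad \|\PP_{\ge2}w\|_{0,\kappa}\les b^{\frac12}.
\]
Interpolating between the two conditions that define $\cS$ gives $\|\psi-\psi^*\|_{9/8,0}\les b^3$, and likewise for $\psi'$. Hence, in the norm $\|\cdot\|_{9/8,0}$,
\[
\PP_1\psi=\PP_1\psi^*+O(b^3)=O(b),\qquad \PP_2\psi=O(b^3),\qquad \PP_{\ge2}\psi=O(b^2),
\]
and the same holds for $\psi'$. Let $\delta r=r[\psi]-r[\psi']$. We estimate its modes, using \eqref{expansion} and Lemma \ref{L-exp} for $k=1,2$.

\textbf{Modes $|k|\ge3$.} By \eqref{full2} and \eqref{kato1}, $\|\cK\delta r\|_{0,\kappa}\les b$. By Proposition \ref{P-linear}(2), the contribution of these modes to $\tn\cdot$ is $O(b^{1/2})$.

\textbf{Modes $|k|=2$.} The difference of the terms that are quadratic in $\PP_1\psi$ is $o(1)+O(b^3)$, by \eqref{crit1}. The other quadratic terms contain $\PP_{\ge2}\psi$, and they give $O(b\cdot b^{1/2}+b^2)$. The terms $r^{(3)}$ and $r^{(4)}$ give $O(b^2)$. The contribution to $\tn\cdot$ is $O(b^{1/4})+o(1)$.

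\textbf{Modes $|k|=1$.} The quadratic terms that couple $\PP_1\psi$ with $\PP_2\psi$ give $O(b\cdot b^{5/4}+b^3)$. Those that couple $\PP_{\ge2}\psi$ with itself give $O(b^2\cdot b^{1/2})$. There are no other quadratic terms. The cubic terms that contain $\PP_{\ge2}\psi$ give $O(b^2\cdot b^{1/2}+b^3)$. The difference of the terms that are cubic in $\PP_1\psi$ is $f^{(3)}+O(b^4)$, where $f^{(3)}$ is taken in the direction $\PP_1w$. The term $r^{(4)}$ gives $O(b^{21/10})$. Thus
\[
\|\cK\,\PP_1(\delta r-f^{(3)})\|_{0,\kappa}\les b^{\frac{21}{10}}.
\]
On these modes the norm of $(1-\cT)^{-1}$ is $\les|D|^{-41/40}\approx b^{-41/20}$. With \eqref{crit2}, we obtain
\[
\|\PP_1(\Phi(\psi)-\Phi(\psi'))-\cP w\|_{0,\kappa}\le Cb^{\frac1{20}}+o(1).
\]
This proves Proposition \ref{P-nonlinear}.

\appendix

\section{Properties of the cubic operator}\label{app}

In \eqref{defN}, put $t-z=pt$ and $t-z-z'=qt$. Then $t-2z-z'=(p+q-1)t$. It follows that $\cN[a_*,a_*,a_*]=b^2I(\sigma)a_*$, where $I(\sigma)=\int d\nu_\sigma$ and
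\[
d\nu_\sigma=(p-1)^2(pq)^{-2+i\sigma}(p+q-1)^{-2-i\sigma}\,dp\,dq\qquad\text{on }1<p<q .
\]

\begin{lemma}\label{L-I}
The measure $\nu_\sigma$ is finite, and there are $\alpha_j>0$ with $\sum_j\alpha_j<\infty$ such that
\[
I(\sigma)=\frac1{2-i\sigma}\sum_{j\ge4}\frac{\alpha_j}{j-1-i\sigma}.
\]
In particular $I(\sigma)\ne0$ for real $\sigma$. The function $\arg I(\sigma)\in(-\pi,\pi)$ is continuous, and it tends to $\pm\pi$ as $\sigma\to\pm\infty$.
\end{lemma}

\begin{proof}
With $p'=1-1/p$ and $q'=1-1/q$, we have $p+q-1=pq(1-p'q')$. So
\[
I(\sigma)=\iint_{0<p'<q'<1}p'^2(1-q')^2(1-p'q')^{-2-i\sigma}dp'dq'=\int_0^1(1-x)^{-2-i\sigma}h(x)\,dx,
\]
where $x=p'q'$ and
\[
h(x)=x^2\int_{\sqrt x}^1\frac{(1-q')^2}{q'^3}\,dq'=\frac x2-2x^{\frac32}+\frac32x^2-\frac12x^2\log x .
\]
The integral formula shows that $h$ vanishes to third order at $x=1$, so $\nu_\sigma$ is finite. Expanding the explicit formula gives $h(1-w)=\sum_{j\ge3}h_jw^j$, with
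\[
h_j=\frac{1-\ell_j}{j(j-1)(j-2)},\qquad \ell_j=2(-1)^j\binom{3/2}{j}\,j(j-1)(j-2).
\]
We have $\ell_3=\frac34$ and $\ell_{j+1}/\ell_j=(j-\frac32)/(j-2)>1$, so $\ell_4=\frac98$. Thus $h_j<0$ for all $j\ge4$. Moreover $h_j=O(j^{-5/2})$, and $\sum_jh_j=h(0)=0$. Therefore
\[
I(\sigma)=\sum_{j\ge3}\frac{h_j}{j-1-i\sigma}=\sum_{j\ge4}|h_j|\Big(\frac1{2-i\sigma}-\frac1{j-1-i\sigma}\Big).
\]
This is the claimed formula, with $\alpha_j=(j-3)|h_j|$. Both factors in it have positive real part. Their arguments tend to $\pm\frac\pi2$ as $\sigma\to\pm\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-cubic}]
Write $a(t)=|t|^{-2+i\sigma}u(\theta)$ with $\theta=\log|t|$. In terms of $u$, the operator $L$ is
\begin{equation}\label{Lconv}
Lu(\theta)=\lambda\int\Big[u(\theta+\log p)+u(\theta+\log q)+\overline{u(\theta+\log(p+q-1))}\Big]d\nu_\sigma,
\end{equation}
where $\lambda=-2(D^{-1}-1)b^2$. The pair $(\lambda,\sigma)$ stays in a compact set. The images of $\nu_\sigma$ under the three logarithms are absolutely continuous. So $L$ acts on the pair $(u,\bar u)$ as
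\[
\int_0^\infty K(\theta')\,(u,\bar u)(\theta+\theta')\,d\theta',
\]
with a $2\times2$ kernel $K\in L^1(0,\infty)$ which depends continuously on $(\lambda,\sigma)$. The norm of $Y_\kappa$ is equivalent to
\[
\sup_{\theta\ge\theta_0}e^{\kappa(\theta-\theta_0)}\|u\|_{L^2(\theta,\theta+1)},\qquad \theta_0=\log\tau_0 .
\]
This gives the bound on $L$.

The function $\det\big(1-\int_0^\infty K(\theta)e^{-z\theta}d\theta\big)$ is holomorphic for $\Re z>0$ and tends to $1$ as $|z|\to\infty$. It therefore has finitely many zeros with $\Re z\ge\frac1{40}$. Choose $\kappa\in[\frac1{40},\frac1{20}]$ so that none lies on the line $\Re z=\kappa$.

Wiener's theorem states that the identity plus an integrable matrix convolution on $\R$ has an inverse of the same form, provided that the determinant of its symbol never vanishes. Hence $e^{\kappa\theta}(1-L)e^{-\kappa\theta}$ is invertible on the uniformly local space $L^2_{\rm uloc}(\R)$. By uniqueness, the inverse preserves pairs of the form $(u,\bar u)$.

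The value $Lu(\theta)$ depends only on the restriction of $u$ to $[\theta,\infty)$. So we obtain a right inverse on $[\theta_0,\infty)$ by extending the data by zero, inverting on $\R$, and restricting. Its norm does not depend on $\theta_0$. The same $\kappa$ works, with a comparable bound, in a neighborhood of $(\lambda,\sigma)$. A finite cover of the compact parameter set makes the bound uniform.
\end{proof}

\end{document}
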